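\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.1cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\DeclareMathOperator{\dvg}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\dpt}{\partial_t}
\newcommand{\Sy}{\mathscr S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Blow-up for two-dimensional viscous compressible flows]{Finite-time blow-up for the two-dimensional compressible Navier--Stokes equations with a hard-sphere pressure law}
\author{Claude}
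\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth solutions of the barotropic Navier--Stokes equations in $\R^2$ can blow up in finite time, without vacuum, boundary or external force. The viscosities may be constant or depend on the density. The pressure is any law that diverges like $(\rho^*-\rho)^{-k}$, $k>2$, at a maximal density $\rho^*$, for instance the Carnahan--Starling law. The data are smooth, compactly supported perturbations of an arbitrary constant state, with arbitrarily small energy. The density reaches $\rho^*$ at one point, and the pressure and the velocity become unbounded. The singularity is asymptotically self-similar, and viscosity acts on it at leading order.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the model}
We study the motion of a compressible viscous fluid in $\R^2$, governed by
\begin{equation}\label{NS}
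\begin{cases}
\dpt\rho+\dvg(\rho u)=0,\\
\dpt(\rho u)+\dvg(\rho u\otimes u)+\nabla P(\rho)=\dvg(2\mu(\rho)\D u)+\nabla(\lambda(\rho)\dvg u).
\end{cases}
\end{equation}
Here $\rho$ is the density, $u$ the velocity and $\D u$ the symmetric part of $\nabla u$. The particles of the fluid have a size, so there is a maximal density $\rho^*$, at which the pressure diverges:
\begin{equation}\label{HP}
P(\rho)=\frac{P_1(\rho)}{(\rho^*-\rho)^k},\qquad P_1\in C^\infty((0,\rho^*]),\qquad P_1(\rho^*)>0,\qquad P'>0.
\end{equation}
The standard example is the Carnahan--Starling law for hard spheres \cite{CS}, for which $k=3$:
\[
P(\rho)=c\rho\,\frac{1+s+s^2-s^3}{(1-s)^3},\qquad s=\rho/\rho^*.
\]
The viscosities satisfy
\begin{equation}\label{HV}
\mu,\lambda\in C^\infty((0,\rho^*]),\qquad \mu>0,\qquad \mu+\lambda\geqslant0,
\end{equation}
and we write $\nu=2\mu+\lambda$. Constant viscosities are allowed.

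Fix a far-field density $\widetilde\rho\in(0,\rho^*)$. Consider data such that $(\rho_0-\widetilde\rho,u_0)\in H^3(\R^2)$ and $\rho_0$ takes values in a compact subset of $(0,\rho^*)$. Their energy is
\[
E_0=\int_{\R^2}\rho_0\Big[\frac{|u_0|^2}2+\int_{\widetilde\rho}^{\rho_0}\frac{P(s)-P(\widetilde\rho)}{s^2}\,ds\Big]dx.
\]
By the classical local theory \cite{VH,Se}, there is a unique maximal solution with $(\rho-\widetilde\rho,u)\in C([0,T),H^3)$ whose density stays, locally in time, in a compact subset of $(0,\rho^*)$. If the data belong to every $H^m$, this solution is smooth on $[0,T)\times\R^2$.

\emph{Our aim is to show that $T$ can be finite. Neither the viscosity nor the infinite pressure barrier prevents a planar flow from reaching the maximal density.}

\subsection{Review of known results}
Global solutions near a constant state go back to Matsumura and Nishida \cite{MN}. Hoff extended the theory to discontinuous densities \cite{H95} and followed their discontinuity curves in the plane \cite{H02}. Zodji \cite{Z} proved global well-posedness of \eqref{NS} in $\R^2$ for small piecewise H\"older data, with a general increasing pressure and density-dependent viscosities. Li and Xin \cite{LX} treated planar flows of small energy with vacuum.

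The central question behind these works is whether smallness is needed in two dimensions. It can be removed when the bulk viscosity is large compared with the data \cite{DM,LZ}. It can also be removed when $\mu$ is constant, $P=\rho^\gamma$ and $\lambda=\rho^\beta$, with $\beta>3$ by Vaigant and Kazhikhov \cite{VK} and $\beta>4/3$ by Huang and Li \cite{HL}. For constant viscosities and $P=\rho^\gamma$, an upper bound on the density rules out blow-up \cite{SZ}, but no such bound is known for large data.

In the opposite direction, Xin's blow-up theorem \cite{X} relies on vacuum. Singularities without vacuum were constructed in three dimensions by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}; see also \cite{BCG}, and \cite{CLZ} for density-dependent viscosities. These are implosions of the Euler equations that are fast enough for viscosity to be negligible, and the Navier--Stokes results are three-dimensional. We know of no earlier example of blow-up from smooth data for the unforced system \eqref{NS} in $\R^2$ with constant viscosities and no vacuum, for any pressure law.

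Laws of the form \eqref{HP} are the basis of the mathematical theory of dense and congested flows. For sufficiently large $k$, global weak solutions exist and satisfy $\rho<\rho^*$ almost everywhere \cite{FZ,PZ,FLM}, and weak--strong uniqueness holds \cite{FLN}. In one dimension, regular solutions stay away from $\rho^*$ \cite{BPZ}. Since the upper bound on the density comes for free, one might expect the same in the plane. We show that this is false, however large $k$ is.

\subsection{Statement of the main result}
Throughout the paper,
\[
a=\frac1{k+1}.
\]

\begin{theo}\label{main}
Assume \eqref{HP}--\eqref{HV} with $k>2$. For every $\widetilde\rho\in(0,\rho^*)$ and $\eps_0>0$ there are radially symmetric data with
\[
\rho_0-\widetilde\rho,\ u_0\in C_c^\infty(\R^2),\qquad 0<\min\rho_0\leqslant\max\rho_0<\rho^*,\qquad E_0<\eps_0,
\]
for which the smooth solution of \eqref{NS} has a maximal time $T<\eps_0$. Moreover:
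\begin{enumerate}
\item There is $C>0$ such that, on $[0,T)\times\R^2$, we have $\rho\geqslant C^{-1}$ and
\[
C^{-1}\min\{1,T-t+|x|^2\}^a\leqslant\rho^*-\rho(t,x)\leqslant C\min\{1,T-t+|x|^2\}^a .
\]
\item There are a smooth function $\mathcal Q>0$ and a smooth vector field $\mathcal U$ with $\dvg\mathcal U<0$ such that, as $t\to T$, locally uniformly in $y$,
\[
\frac{\rho^*-\rho(t,\sqrt{T-t}\,y)}{(T-t)^a}\longrightarrow\mathcal Q(y),\qquad (T-t)^{\frac12-a}\,u(t,\sqrt{T-t}\,y)\longrightarrow\mathcal U(y).
\]
\end{enumerate}
In particular, $P(\rho(t,0))$ blows up like $(T-t)^{-\frac k{k+1}}$, and $\norm{u(t)}_{L^\infty}\geqslant c\,(T-t)^{-\frac{k-1}{2(k+1)}}$ for $t$ near $T$.
\end{theo}

\begin{rema}
For these pressure laws, the smallness assumption of results such as \cite{Z} cannot be dropped, nor replaced by smallness of the energy alone. This is so even for constant viscosities and smooth data. The density stays between two positive constants while the velocity blows up. Adding a third variable on which nothing depends gives singular solutions in $\R^2\times\mathbb T$.
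\end{rema}

\begin{rema}
The profile does not solve the Euler equations. It balances inertia, pressure and viscosity in a limit system that describes the fluid near $\rho^*$. The main new step is its construction, by shooting and without numerical input.

The other ingredients follow known ideas. Combining the density with a potential of the velocity is the device of Kazhikhov and Shelukhin \cite{KS} and of \cite{H95,VK}. Writing the linearized operator as a dissipative operator plus a compact one, and tuning finitely many modes of the data, is the strategy of \cite{MRRS}. Our barriers for the profile equation are suggested by the geometry of canards at a folded saddle \cite{SW}, but we use no result of that theory.
\end{rema}

\begin{rema}
The theorem does not cover $k\leqslant2$, which includes the van der Waals exponent $k=1$. The problem for $P=\rho^\gamma$ is not settled here either. We make no claim about stability of the singularity.
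\end{rema}

\noindent\textbf{Outline of the paper.} Section \ref{sketch} reformulates the equations and states the intermediate results. Section \ref{proofs} proves them and concludes. The Appendix contains the Lagrangian computation and the properties of our weighted spaces.

\section{Sketch of the proof of the main result}\label{sketch}

By rescaling $\rho$, $t$ and $x$ we may assume
\[
\rho^*=1,\qquad \nu(1)=1,\qquad P_1(1)=\theta,
\]
where $\theta>0$ is any prescribed number. We take the one given by Proposition \ref{profile} below. We also shift time so that the solution lives on $[-T,0)$, and we put $\tau=-t$.

\subsection{Lagrangian formulation}
For a radial function $F$, let $\overline F(z)=2\int_0^1F(sz)\,s\,ds$ be its mean over the disc of radius $|z|$. For a radial vector field $W$, let $IW$ be the radial function with $\nabla IW=W$ and $IW(0)=0$.

We describe the density by the free volume $q=1/\rho-1$, or equivalently by
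\[
h=f(q):=\int_0^q\nu\Big(\frac1{1+s}\Big)\frac{ds}{1+s}.
\]
We regard $q$, $\mu$ and $\kappa:=f'(q)$ as functions of $h$. They are smooth on $[0,f(\infty))$, and $\kappa(0)=1$. The pressure becomes $p(h)=\theta h^{-k}p_1(h)$, where $p_1$ is smooth on the same interval and $p_1(0)=1$. Consider the following system for radial functions $(\xi,h)(t,z)$:
\begin{equation}\label{Lag}
\begin{cases}
\dpt h=\cA[h]\,\Delta\xi+\cB[h]\,\overline{\Delta\xi},\\[2pt]
\dpt(h-\xi)=p(h)+\frac12I\big(\overline{\Delta\xi}\;\nabla(\xi+2\mu(h))\big),
\end{cases}
\qquad
\begin{aligned}\cA[h]&=\kappa(h)(1+\overline q),\\ \cB[h]&=\kappa(h)(q-\overline q).\end{aligned}
\end{equation}

\begin{lemm}\label{lagr}
Let $(\xi,h)$ be a radial solution of \eqref{Lag}, continuous in time with values in $C^4_{\rm loc}$, with $0<h<f(\infty)$. Then $X(t,z)=(1+\overline q)^{1/2}z$ is a diffeomorphism of $\R^2$, and
\[
\rho(t,X)=(1+q)^{-1},\qquad u(t,X)=(1+\overline q)^{1/2}\,\nabla\xi
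\]
define a solution of \eqref{NS}.
\end{lemm}

\subsection{The self-similar profile}
When $\xi$ and $h$ are small, \eqref{Lag} reduces to
\begin{equation}\label{red}
\dpt h=\Delta\xi,\qquad \dpt(h-\xi)=\theta h^{-k}.
\end{equation}
Let $\jy=(1+|y|^2)^{1/2}$. We denote by $\Sy^\beta$ the class of smooth functions on $\R^2$ such that $|\nabla^jF|\leqslant C_j\jy^{\beta-j}$ for all $j$.

\begin{prop}\label{profile}
Let $k>2$. There are $\theta>0$ and radial functions $Q,\Xi\in\Sy^{2a}$ with
\[
Q(0)=1,\qquad Q\geqslant c\jy^{2a},\qquad\Delta\Xi<0,
\]
such that $\xi^0=\tau^a\,\Xi(z/\sqrt\tau)$ and $h^0=\tau^aQ(z/\sqrt\tau)$ solve \eqref{red} for $t<0$.
\end{prop}

\subsection{The linearized equations}
Let $\widetilde h=f(1/\widetilde\rho-1)$ and fix $h_1\in(\widetilde h,f(\infty))$. Take $R\in(0,1)$ so small that $h^0\leqslant\widetilde h$ for $|z|\leqslant R$ and $\tau\leqslant R^2$. Let $\chi=\chi_0(z/R)$ be a radial cut-off, with $0\leqslant\chi\leqslant1$, equal to $1$ for $|z|\leqslant R/2$ and supported in $|z|<R$. Our approximate solution is
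\[
\xi_\sharp=\chi\xi^0=:\tau^a\Xi_\sharp,\qquad h_\sharp=\chi h^0+(1-\chi)\widetilde h=:\tau^aH_\sharp .
\]
We use the variables $y=z/\sqrt\tau$ and $s=-\log\tau\geqslant s_0=-\log T$, where $T\leqslant R^2$. Constants may depend on $R$, but not on $s$ or $T$. This convention applies also to membership in $\Sy^\beta$, which always refers to the variable $y$.

Put $A=\cA[h_\sharp]$, $B=\cB[h_\sharp]$ and $V=k\theta Q^{-k-1}$. Proposition \ref{profile} and \eqref{avg} give
\begin{equation}\label{symb}
\begin{gathered}
h_\sharp\asymp\min\{1,\tau+|z|^2\}^a,\qquad A\geqslant c,\qquad \Xi_\sharp\in\Sy^{2a},\qquad 0<V\in\Sy^{-2},\\
h_\sharp,\ H_\sharp^{-1},\ H_\sharp^{-k},\ A,\ B\in\Sy^0,\qquad h_\sharp,\ A-1,\ B\in\tau^a\Sy^{2a}.
\end{gathered}
\end{equation}
We look for a solution of \eqref{Lag} of the form
\begin{equation}\label{ansatz}
\xi=\xi_\sharp+\tau^a\psi_1,\qquad h=h_\sharp+\tau^a\psi,\qquad\psi:=\psi_1+\psi_2 .
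\end{equation}
With $\Lambda=a-\frac12y\cdot\nabla$, the pair $\Psi=(\psi_1,\psi_2)$ must solve
\begin{equation}\label{lin}
\partial_s\Psi=L_A\Psi+(F_1-F_2,\,F_2),\qquad L_A\Psi:=\big(A\Delta\psi_1+\Lambda\psi_1+V\psi,\ \Lambda\psi_2-V\psi\big).
\end{equation}
The source $F=F(\Psi)$ is given by
\begin{align*}
F_1&=\tau^{1-a}\big\{\cA[h]\Delta_z\xi+\cB[h]\overline{\Delta_z\xi}-\dpt h_\sharp\big\}-A\Delta\psi_1,\\
F_2&=\tau^{1-a}\big\{p(h)-\dpt(h_\sharp-\xi_\sharp)\big\}+V\psi+\mathcal N,\qquad
\mathcal N=\tfrac12\tau^aI\Big(\overline{\Delta(\Xi_\sharp+\psi_1)}\;\nabla\big(\Xi_\sharp+\psi_1+2\tau^{-a}\mu(h)\big)\Big).
\end{align*}

Let $H^m_\beta$ be the Hilbert space with norm
\[
\norm F_{m,\beta}^2=\sum_{j\leqslant m}\int_{\R^2}\jy^{2(j-\beta-1)}|\nabla^jF|^2dy .
\]
We write $|F|_\beta=\sup\jy^{-\beta}|F|$ and $|\psi|_*=\sup_y|\psi|/H_\sharp$. Set $b=3a$, so that $2a<b<1$. For $\omega>0$, let $\cX$ and $\cY$ be the Banach spaces of radial pairs on $[s_0,\infty)\times\R^2$ with norms
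\begin{align*}
\norm\Psi_\cX&=\norm{e^{\omega s}\Psi}_{(L^2\cap L^\infty)(H^6_b)}+\norm{e^{\omega s}\psi_1}_{L^2(H^7_{b+1})}+\sup_s|\psi|_*,\\
\norm F_\cY&=\norm{e^{\omega s}F_1}_{L^2(H^5_{b-1})}+\norm{e^{\omega s}F_2}_{L^2(H^6_b)} .
\end{align*}
Elements of $\cX$ are required to be continuous with values in $H^6_b$.

\begin{lemm}\label{linear}
There are $\omega\in(0,a/4)$ and a finite-dimensional space $Z$ of radial pairs in $C_c^\infty(\R^2)$ with the following property. For $T$ small and every $F\in\cY$, the linear system \eqref{lin} has a unique solution $\Psi\in\cX$ with $\Psi(s_0)\in Z$, and $\norm\Psi_\cX\leqslant C\norm F_\cY$.
\end{lemm}

\subsection{Final estimates}
The last ingredient says that $F$ is a small perturbation.

\begin{lemm}\label{nonlinear}
Let $0<\eps\leqslant1/2$ satisfy $(1+\eps)\widetilde h\leqslant h_1$. If $\norm\Psi_\cX,\norm{\Psi'}_\cX\leqslant\eps$, then
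\[
\norm{F(0)}_\cY\leqslant CT^{a-\omega},\qquad\norm{F(\Psi)-F(\Psi')}_\cY\leqslant C(\eps+T^a)\norm{\Psi-\Psi'}_\cX,
\]
with $C$ independent of $\eps$ and $T$.
\end{lemm}

Theorem \ref{main} then follows from the contraction principle.

\section{Proofs}\label{proofs}

\subsection{Proof of Proposition \ref{profile}}
\ 

\smallskip\noindent\textbf{The profile equations.}
We regard $Q$ and $\Xi$ as functions of $\eta=|y|^2/4$, so that $\Delta=\partial_\eta\eta\partial_\eta$. Put $D=\Delta\Xi$, $J=-\eta\Xi'$ and $V=k\theta Q^{-k-1}$. Since $ak=1-a$, system \eqref{red} becomes
\begin{equation}\label{ode0}
\eta Q'=aQ+D,\qquad a\Xi+J=\theta Q^{-k}-D .
\end{equation}
Differentiating the second equation leads to
\begin{equation}\label{ode}
\eta Q'=aQ+D,\quad J'=-D,\quad\eta D'=(\eta-V)D+a(J-VQ),\qquad(Q,J,D)(0)=(1,0,-a).
\end{equation}
Conversely, given a solution of \eqref{ode}, define $\Xi$ by the second equation of \eqref{ode0}. Then $\eta\Xi'=-J$ and $\Delta\Xi=D$.

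System \eqref{ode} has the form $\eta w'=G(\eta,w,\theta)$ with $G$ analytic and $G(0,w(0),\theta)=0$. The eigenvalues of $\partial_wG$ at that point are $0$, $0$ and $a-k\theta$. For $\theta\geqslant0$ none is a positive integer. By the Briot--Bouquet theorem there is a unique solution analytic near $\eta=0$, and it depends analytically on $\theta$.

For $\theta>0$, let $[0,\eta_*(\theta))$ be the maximal interval on which the solution exists with $Q>0$ and $D<0$. There $J$ increases, while $\Xi$ and $\eta^{-a}Q$ decrease, and
\begin{equation}\label{basic}
J=(1+a)\int_0^\eta Q-\eta Q,\qquad 0<\theta Q^{-k}-D=a\Xi+J,\qquad\Xi(0)=1+\theta/a .
\end{equation}
So $Q$, $1/Q$, $J$ and $D$ are bounded on bounded subintervals. Hence, if $\eta_*<\infty$, the solution continues past $\eta_*$ and $D(\eta_*)=0$.

This zero is simple. Indeed, $D=D'=0$ would give $\eta D''=-a(VQ)'=ka^2VQ/\eta>0$, which is impossible since $D<0$ on the left. Therefore
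\[
\mathcal O=\{\theta>0:\ \eta_*(\theta)<\infty\}
\]
is open, and $\eta_*$ is continuous on $\mathcal O$. We shall find the profile on the boundary of $\mathcal O$.

\smallskip\noindent\textbf{Step 1: small values of $\theta$ belong to $\mathcal O$.}
For $\theta=0$ the solution is $Q=\Xi=\sum c_n\eta^n$, with $c_0=1$ and $(n+1)^2c_{n+1}=(n-a)c_n$. All $c_n$ with $n\geqslant1$ are negative. So for $\alpha\in(0,1/2]$ this function takes the value $\alpha$ at a unique point $\eta_\alpha\in[\eta_{1/2},1/a]$.

By continuity in $\theta$ there is $c>0$, independent of $\alpha$, such that for all sufficiently small $\theta$, depending on $\alpha$,
\[
Q\leqslant2\ \text{ on }[0,\eta_\alpha],\qquad Q(\eta_\alpha)\leqslant2\alpha,\qquad J(\eta_\alpha)\geqslant c,\qquad\Xi(0)\leqslant2 .
\]
Suppose that $\eta_*=\infty$. For $\eta\geqslant\eta_\alpha$ we have $Q\leqslant2\alpha(\eta/\eta_\alpha)^a$ and $J\geqslant c$. By \eqref{basic} and $\eta\Xi'=-J$,
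\[
0<a\Xi+J\leqslant2a-ac\log(a\eta)+C(1+\alpha\eta^{1+a}),
\]
with $C$ independent of $\alpha$. Choosing $\eta$ large and then $\alpha$ small gives a contradiction.

\smallskip\noindent\textbf{Step 2: barriers for large $\eta$.}
On $(0,\eta_*)$ set
\[
S=\frac V\eta,\qquad\vph=\frac J{\eta Q},\qquad Y=-\frac{\eta Q'}{aQ},\qquad M=(1+\vph)S^{-a}.
\]
Then $S,\vph>0$, and $D<0$ means $Y>-1$. A dot denotes the derivative in $\sigma=\log\eta$. From \eqref{ode},
\begin{equation}\label{sys}
\begin{aligned}
\dot S&=S(Y-1),&\qquad\dot Y&=\eta\big[(1-S)Y+1-\vph\big]+aY(1+Y),\\
\dot\vph&=a(1+\vph)Y+a-\vph,&\dot M&=\frac{2a-(1-a)\vph}{1+\vph}\,M .
\end{aligned}
\end{equation}
In particular $\dot S\geqslant-2S$ and $\dot\vph\geqslant-(1+a)\vph$.

Since $k>2$, we can fix $\vph_1$ with
\[
\frac{2a}{1-a}=\frac2k<\vph_1<1 .
\]
Then there is $c_1>0$ such that
\begin{equation}\label{Mdec}
\dot M\leqslant-c_1M\qquad\text{whenever }\vph\geqslant\vph_1 .
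\end{equation}
Next fix $\delta\in(0,1/4)$ so small that
\begin{gather}
1+\vph_1\leqslant(2-4\delta)(1-2\delta)^a,\label{C1}\\
(1-\delta)^{-a}(1+v)(\vph_1/v)^{c_1/(1+a)}<2-4\delta\qquad\text{for all }v\in[\vph_1,1+2\delta].\label{C2}
\end{gather}
This is possible because both inequalities are strict for $\delta=0$. Put $\eta_0=16/\delta^2$ and $\sigma_0=\log\eta_0$. In the rest of this step all times lie in $[\sigma_0,\log\eta_*)$. Define
\[
\mathcal T=\{S>1-\delta,\ M<2-4\delta\},\qquad\Sigma=\{Y\geqslant\tfrac4\delta(\vph-\vph_1)_+\}.
\]
We call the solution \emph{trapped} if it lies in $\mathcal T$ at one such time. By \eqref{C1},
\begin{equation}\label{inT}
\vph\leqslant\vph_1\ \text{ and }\ S>1-\delta\quad\Longrightarrow\quad\text{the solution lies in }\mathcal T .
\end{equation}

\smallskip
\emph{(a) A trapped solution has $\eta_*=\infty$.}
We show that the inequalities $M<2-4\delta$, $Y>-1$ and $S>1-2\delta$ persist. Suppose one of them first fails at $\sigma_2$.

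If $M(\sigma_2)=2-4\delta$, then $\vph\geqslant\vph_1$ by \eqref{C1}. So $\dot M<0$, which is impossible.

If $Y(\sigma_2)=-1$, then $\dot Y=\eta(S-\vph)$. For $S\leqslant1$ we have $\vph\leqslant1-4\delta<S$, and for $S\geqslant1$ we have $\vph<2S^a-1\leqslant S$. So $\dot Y>0$, which is impossible.

Finally, let $S(\sigma_2)=1-2\delta$. As $\dot S\geqslant-2S$, the interval $[\sigma_2-\delta/2,\sigma_2]$ comes after the time spent in $\mathcal T$, and $S\leqslant1-\delta$ on it. There $\vph\leqslant1-4\delta$, so $\dot Y\geqslant2\delta\eta-a\geqslant\delta\eta_0$. Thus $Y(\sigma_2)\geqslant7$ and $\dot S(\sigma_2)>0$, which is again impossible.

\smallskip
\emph{(b) Suppose the solution lies in $\Sigma$ at a time when $S\leqslant1-\delta/2$. As long as $S\leqslant1-\delta/2$, it stays in $\Sigma$ and $\dot Y>0$. Moreover, $S$ exceeds $1-\delta/2$ at some later time.}
In this region $\vph\leqslant\vph_1+\delta Y/4$, so
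\[
\dot Y\geqslant\eta\big(\tfrac\delta4Y+1-\vph_1\big)+aY(1+Y)>0 .
\]
On the boundary $Y=\frac4\delta(\vph-\vph_1)\geqslant0$ we have $\frac4\delta\dot\vph\leqslant aY(\frac8\delta+Y)$, because $a<\vph_1<1$. Since $\eta\delta/4\geqslant8a/\delta$, it follows that $\dot Y>\frac4\delta\dot\vph$ there. This proves invariance. If $S\leqslant1-\delta/2$ for ever, then $Y\to\infty$, and \eqref{sys} gives $S\to\infty$, a contradiction.

\smallskip
\emph{(c) Suppose $\vph=\vph_1$ and $\dot\vph=0$ at a time $\sigma_t$ with $M(\sigma_0)e^{-c_1(\sigma_t-\sigma_0)}<2-4\delta$. Then the solution is trapped.}
By \eqref{inT} we may assume $S(\sigma_t)\leqslant1-\delta$. On $\{\vph=\vph_1\}$, the sign of $\dot\vph$ is that of $Y-Y_1$, where
\[
Y_1=\frac{\vph_1-a}{a(1+\vph_1)}>0 .
\]
So $Y(\sigma_t)=Y_1$, the solution lies in $\Sigma$ at $\sigma_t$, and $\ddot\vph(\sigma_t)=a(1+\vph_1)\dot Y>0$. By (b), $Y$ increases after $\sigma_t$ until $S=1-\delta/2$. During that time $\vph\geqslant\vph_1$, so $M$ decreases. It therefore suffices to prove that
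\begin{equation}\label{goal}
M(\sigma_t)<2-4\delta .
\end{equation}

Let $[\sigma_1,\sigma_t]\subset[\sigma_0,\sigma_t]$ be the maximal interval on which $S\leqslant1-\delta/2$. We claim that $\vph>\vph_1$ on $[\sigma_1,\sigma_t)$. This holds just before $\sigma_t$. At a last earlier time with $\vph=\vph_1$ we would have $\dot\vph\geqslant0$, hence $Y\geqslant Y_1$. Then (b) would give $Y(\sigma_t)>Y_1$, which is false. So \eqref{Mdec} applies on $[\sigma_1,\sigma_t]$. If $\sigma_1=\sigma_0$, this proves \eqref{goal}.

Otherwise $S(\sigma_1)=1-\delta/2$ and $\dot S(\sigma_1)\leqslant0$, that is, $Y(\sigma_1)\leqslant1$. Let $\sigma_2\leqslant\sigma_t$ be the first later time with $S=1-\delta$. Then $\sigma_2-\sigma_1\geqslant\delta/4$. Suppose that $\vph>1+2\delta$ on all of $[\sigma_1,\sigma_2]$. There, as long as $Y\leqslant1$,
\[
\dot Y\leqslant-\delta\eta+2a\leqslant-\delta\eta_0/2 .
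\]
This gives $Y(\sigma_2)\leqslant-1$, a contradiction.

So there is $\sigma_3\in[\sigma_1,\sigma_2]$ with $v:=\vph(\sigma_3)\in[\vph_1,1+2\delta]$, and $M(\sigma_3)\leqslant(1-\delta)^{-a}(1+v)$. From $\dot\vph\geqslant-(1+a)\vph$ we get $\sigma_t-\sigma_3\geqslant\frac1{1+a}\log(v/\vph_1)$. Now \eqref{Mdec} and \eqref{C2} give \eqref{goal}.

\smallskip\noindent\textbf{Step 3: large values of $\theta$ do not belong to $\mathcal O$.}
As long as $\eta\leqslant\eta_0$, $Q\leqslant2$ and $D\leqslant0$, \eqref{basic} gives $J\leqslant4\eta$ and $a\Xi\geqslant\theta-4\eta_0$. At a first zero of $D$ we would have, by \eqref{ode},
\[
4\eta_0\geqslant J\geqslant VQ\geqslant2^{-k}k\theta .
\]
At a first point where $Q=2$ we would have, by \eqref{ode0},
\[
0\leqslant\eta Q'\leqslant2a+2^{-k}\theta-\theta+4\eta_0 .
\]
Both are impossible for large $\theta$. Hence $Q<2$ and $D<0$ on $[0,\eta_0]$. As $\theta\to\infty$, it follows that
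\[
S(\sigma_0)\to\infty,\qquad M(\sigma_0)=(1+a)(k\theta)^{-a}\eta_0^{a-1}\int_0^{\eta_0}Q\to0 .
\]
So the solution is trapped, and (a) applies.

\smallskip\noindent\textbf{Step 4: choice of $\theta$.}
By Steps 1 and 3,
\[
\theta^*=\sup\{\theta>0:\ (0,\theta)\subset\mathcal O\}
\]
is positive and finite. Since $\mathcal O$ is open, $\eta_*(\theta^*)=\infty$. Being trapped is an open condition on $\theta$ which excludes $\theta\in\mathcal O$. So no solution with $0<\theta\leqslant\theta^*$ is trapped.

For $\theta$ near $\theta^*$, the value $M(\sigma_0)$ is bounded. By (c), there is $\sigma_4\geqslant\sigma_0$ such that all zeros of $\vph-\vph_1$ in $[\sigma_4,\log\eta_*)$ are simple, for all $\theta\leqslant\theta^*$ near $\theta^*$. Increase $\sigma_4$ slightly if necessary. We can then find $\theta_1<\theta^*$ such that this simplicity holds, $\log\eta_*>\sigma_4$ and $\vph(\sigma_4)\neq\vph_1$, for all $\theta\in[\theta_1,\theta^*]$.

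For $\theta\in[\theta_1,\theta^*)$, let $N(\theta)$ be the number of times $\vph$ crosses $\vph_1$ upwards in $(\sigma_4,\log\eta_*)$. At the right endpoint $Y=-1$, so $\dot\vph=-(1+a)\vph<0$. Thus upward crossings can neither enter nor leave through an endpoint, and they are all transversal. Hence $N$ is finite and locally constant, so it is constant.

If $\vph-\vph_1$ had infinitely many zeros in $[\sigma_4,\infty)$ for $\theta=\theta^*$, continuous dependence would give $N(\theta)\to\infty$ as $\theta\to\theta^*$. So for $\theta=\theta^*$, which we now fix, $\vph-\vph_1$ eventually has a constant sign.

If this sign is positive, then $M\to0$ by \eqref{Mdec}. Then $S=((1+\vph)/M)^{1/a}\to\infty$ and the solution is trapped, which is excluded. So $\vph<\vph_1$ for large $\sigma$, and $S\leqslant1-\delta$ for large $\sigma$ by \eqref{inT}. If $Y\geqslant0$ at a large time, the solution lies in $\Sigma$, and (b) contradicts this bound on $S$. We conclude that
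\begin{equation}\label{good}
D<0\ \text{ on }[0,\infty),\qquad Q'>0\ \text{ for large }\eta .
\end{equation}

\smallskip\noindent\textbf{Step 5: behaviour at infinity.}
For large $\eta$, \eqref{good} shows that $V$ and $VQ$ are bounded and that $|D|\leqslant aQ\leqslant C\eta^a$. We use the following fact. If $w$ grows at most polynomially and $j\in\{0,1\}$, then
\begin{equation}\label{fact}
\eta w'=(\eta-V)w+O(\eta^a\log^j\eta)\quad\Longrightarrow\quad w=O(\eta^{a-1}\log^j\eta).
\end{equation}
It follows by variation of constants from $+\infty$, since $1-V/\eta\geqslant1/2$ for large $\eta$.

The function $W=J+D$ satisfies
\[
\eta W'=aJ-V\eta Q'\leqslant aW+a|D| .
\]
Hence $J=O(\eta^a\log\eta)$, and \eqref{fact} gives $D=O(\eta^{a-1}\log\eta)$. Repeating the argument gives $J=O(\eta^a)$ and $D=O(\eta^{a-1})$.

Therefore $(\eta^{-a}Q)'=\eta^{-a-1}D=O(\eta^{-2})$, and $Q=c\eta^a+O(\eta^{a-1})$ for some $c\geqslant0$. Since $Q$ is positive and eventually increasing, $c>0$.

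We now show by induction that $D_j:=(\eta\partial_\eta)^jD=O(\eta^{a-1})$. Each $D_j$ grows at most polynomially, by \eqref{ode}. Assume the bound for all orders below $j$. Then $(\eta\partial_\eta)^iQ$ and $(\eta\partial_\eta)^iJ$ are $O(\eta^a)$, and $(\eta\partial_\eta)^iV=O(\eta^{-1})$, for $i\leqslant j$. Differentiating \eqref{ode} gives $\eta D_j'=(\eta-V)D_j+O(\eta^a)$, and \eqref{fact} applies.

Thus $Q$ and $\Xi=(\theta Q^{-k}-D-J)/a$ belong to $\Sy^{2a}$ as functions of $y$. This proves Proposition \ref{profile}.\qed

\subsection{Proof of Lemma \ref{linear}}
For $\vartheta\in[0,1]$, let $A_\vartheta=1+\vartheta(A-1)$. These functions are bounded below and bounded in $\Sy^0$, uniformly in $\vartheta$. We write $L$ for the operator $L_A$ with $A$ replaced by $1$; it does not depend on $s$.

\smallskip\noindent\textbf{A G\aa rding inequality.}
Let $m\in\{4,6\}$, and let $\langle\cdot,\cdot\rangle$ be the scalar product of $H^m_b$. We claim that
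\begin{equation}\label{gard}
\langle L_{A_\vartheta}\Psi,\Psi\rangle\leqslant-\frac a4\norm\Psi_{m,b}^2-c\norm{\psi_1}_{m+1,b+1}^2+C\nor m_0,\qquad \nor m_0:=\norm\Psi_{0,b+1}^2 .
\end{equation}
Integration by parts, together with $b=3a<1$, gives
\[
\langle\Lambda G,G\rangle=\sum_{j\leqslant m}\int\Big(a-\frac b2-\frac{j-b-1}{2\jy^2}\Big)\jy^{2(j-b-1)}|\nabla^jG|^2\leqslant-\frac a2\norm G_{m,b}^2+C\norm G_{1,b+1}^2 .
\]
It also gives
\begin{gather}
\langle A_\vartheta\Delta\psi_1,\psi_1\rangle\leqslant-c\norm{\psi_1}_{m+1,b+1}^2+C\norm{\psi_1}_{m+1,b+1}\norm{\psi_1}_{m,b+1},\notag\\
|\langle G,\psi_1\rangle|\leqslant C\norm G_{m-1,b-1}\norm{\psi_1}_{m+1,b+1}.\label{dual}
\end{gather}
We apply \eqref{dual} to $G=V\psi$, for which $\norm G_{m-1,b-1}\leqslant C\norm\Psi_{m-1,b+1}$. In $-\langle V\psi,\psi_2\rangle$, the term containing $V|\nabla^m\psi_2|^2$ has a good sign. So
\[
-\langle V\psi,\psi_2\rangle\leqslant C\norm{\psi_2}_{m,b}\big(\norm{\psi_1}_{m,b+1}+\norm{\psi_2}_{m-1,b+1}\big).
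\]
Finally, for every $\gamma>0$, interpolation gives
\[
\norm{\psi_1}_{m,b+1}+\norm\Psi_{m-1,b+1}\leqslant\gamma\big(\norm{\psi_1}_{m+1,b+1}+\norm\Psi_{m,b}\big)+C_\gamma\norm\Psi_{0,b+1}.
\]
Taking $\gamma$ small and using Young's inequality proves \eqref{gard}.

\smallskip\noindent\textbf{Spectral decomposition.}
The operator $L$ is a bounded perturbation of the generator of
\[
(\psi_1,\psi_2)\longmapsto e^{as}\big(e^{(1-e^{-s})\Delta}\psi_1,\ \psi_2\big)(e^{-s/2}y).
\]
So it generates a strongly continuous semigroup on the radial pairs in each $H^m_b$, and $H^{m+2}_b$ is a core.

Let $\mathcal H$ be the space of radial pairs in $H^4_b$. Define the symmetric operator $K$ on $\mathcal H$ by $\langle K\Psi,\Psi\rangle=\norm\Psi_{0,b+1}^2$. It is compact, and \eqref{gard} gives $\norm{e^{s(L-CK)}}\leqslant e^{-as/4}$. A compact perturbation of the generator does not change the essential growth bound \cite[Section IV.2]{EN}. So the essential growth bound of $e^{sL}$ is at most $-a/4$.

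By \cite[Section V.3]{EN}, each half-plane $\{\operatorname{Re}\zeta\geqslant-\omega\}$ with $\omega<a/4$ contains only finitely many points of the spectrum, all eigenvalues of finite multiplicity. Fix $\omega\in(0,a/4)$ with no eigenvalue on the line $\operatorname{Re}\zeta=-\omega$, and let $\Pi$ be the corresponding spectral projection. It is real and has finite rank. By the same reference there are $\omega''<\omega<\omega'$ such that
\[
\norm{e^{sL}(1-\Pi)}\leqslant Ce^{-\omega's},\qquad\norm{e^{-sL}\Pi}\leqslant Ce^{\omega''s}\qquad(s\geqslant0).
\]
By density, there is a space $Z$ of radial $C_c^\infty$ pairs that $\Pi$ maps isomorphically onto its range.

Let $e^{\omega s}G\in L^2(\mathcal H)$. The equation $\partial_s\Psi=L\Psi+G$ has a unique mild solution with $\Psi(s_0)\in Z$ and $e^{\omega s}\Psi$ bounded in $\mathcal H$. Indeed, we must have
\[
\Pi\Psi(s)=-\int_s^\infty e^{(s-s')L}\Pi G(s')\,ds' .
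\]
This determines $\Psi(s_0)\in Z$, and Duhamel's formula then gives $(1-\Pi)\Psi$. By Young's inequality for convolutions,
\begin{equation}\label{low}
\norm{e^{\omega s}\Psi}_{(L^2\cap L^\infty)(\mathcal H)}\leqslant C\norm{e^{\omega s}G}_{L^2(\mathcal H)} .
\end{equation}

\smallskip\noindent\textbf{A priori estimate.}
Let $\Psi\in\cX$ solve \eqref{lin} with $A$ replaced by $A_\vartheta$, and let $\Psi(s_0)\in Z$. By \eqref{symb},
\[
\norm{(A-1)\Delta\psi_1}_{4,b}\leqslant C\tau^a\norm{\psi_1}_{6,b}.
\]
So \eqref{low} bounds the $\mathcal H$ norms of $\Psi$ by $C\norm F_\cY+CT^a\norm\Psi_\cX$.

Next we perform the energy estimate in $H^6_b$ with the weight $e^{2\omega s}$. We use \eqref{gard}, \eqref{dual}, the inequality $\omega<a/4$ and the equivalence of all norms on $Z$. This bounds the first two terms of $\norm\Psi_\cX$ by the same quantity. The computation is justified by approximating the source of the equation for $L$ by smooth compactly supported functions.

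It remains to estimate $|\psi|_*$. Adding the two equations gives, at fixed $z$,
\[
\dpt(\tau^a\psi)=\tau^{a-1}(A_\vartheta\Delta\psi_1+F_1).
\]
Since $b<1$, the bracket is bounded in $L^\infty(\R^2)$ by $C(\norm{\psi_1}_{6,b}+\norm{F_1}_{5,b-1})$, which is integrable in $s$.

Given $(\tau,z)$, integrate from the time $\tau_1=\min\{T,\max\{\tau,|z|^2\}\}$. At that time either $|y|\leqslant1$ or $\Psi\in Z$. In both cases $|\psi|\leqslant C\norm\Psi_{6,b}$ at the point considered. Hence
\[
|\tau^a\psi|\leqslant C\tau_1^a\big(\norm F_\cY+T^a\norm\Psi_\cX\big),
\]
and $\tau_1^a\leqslant Ch_\sharp$ by \eqref{symb}. For small $T$ we conclude that
\begin{equation}\label{apriori}
\norm\Psi_\cX\leqslant C\norm F_\cY\qquad\text{uniformly in }\vartheta\in[0,1].
\end{equation}

\smallskip\noindent\textbf{Existence.}
For $\vartheta=0$, take the solution given by \eqref{low}. Its initial value is smooth, and the preceding estimates show that it belongs to $\cX$. The map $\Psi\mapsto((A-1)\Delta\psi_1,0)$ is bounded from $\cX$ to $\cY$. By \eqref{apriori} and a Neumann series, solvability extends from $\vartheta$ to $\vartheta+c$, with $c>0$ fixed. After finitely many steps we reach $\vartheta=1$. Uniqueness follows from \eqref{apriori}.\qed

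\subsection{Proof of Lemma \ref{nonlinear}}
We use the calculus of Appendix \ref{spaces}. Since $|\psi|_*\leqslant\eps$, we have $h_\sharp/2\leqslant h\leqslant h_1$, and likewise for $h'$. Put
\[
d(s)=\norm{\Psi-\Psi'}_{6,b}+|\psi-\psi'|_*\big(\norm\Psi_{6,b}+\norm{\Psi'}_{6,b}\big).
\]
Then $\norm{e^{\omega s}d}_{L^2\cap L^\infty}\leqslant C\norm{\Psi-\Psi'}_\cX$. Let $\Gamma[h]$ be any of $\mu(h)$, $\cA[h]$, $\cB[h]$. By \eqref{tame}--\eqref{avg},
\begin{equation}\label{coef}
|\Gamma[h]-\Gamma[h']|_0\leqslant C|\psi-\psi'|_*,\qquad\norm{\Gamma[h]-\Gamma[h']}_{6,b}\leqslant C\tau^ad(s).
\end{equation}

\smallskip\noindent\textbf{The residual.}
For $|z|\leqslant R/2$, equation \eqref{red} gives
\[
F_1(0)=(A-1)\Delta\Xi+B\,\overline{\Delta\Xi},\qquad F_2(0)-\mathcal N(0)=\theta Q^{-k}\big(p_1(h^0)-1\big).
\]
Both satisfy the bounds of $\tau^a\Sy^{4a-2}$.

For $|z|\geqslant R/2$, the terms in braces in the definitions of $F_1(0)$ and $F_2(0)$ have bounded $z$-derivatives of all orders. Here we use \eqref{red} for the time derivatives. For $|z|\geqslant R$, the first brace vanishes and the second is constant.

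Hence $F_1(0)\in\tau^a\Sy^{4a-2}$ and $F_2(0)-\mathcal N(0)\in\tau^a\Sy^0$. By \eqref{hardy}, $\norm{\mathcal N(0)}_{6,b}\leqslant C\tau^a$. Since $4a-2<b-1$ and $b>0$, we obtain $\norm{F(0)}_\cY\leqslant CT^{a-\omega}$.

\smallskip\noindent\textbf{Estimate for $F_1$.}
We have
\[
F_1(\Psi)-F_1(0)=(\cA[h]-A)\Delta(\Xi_\sharp+\psi_1)+(\cB[h]-B)\overline{\Delta(\Xi_\sharp+\psi_1)}+B\,\overline{\Delta\psi_1}.
\]
The last term equals $\kappa(h_\sharp)\nabla\overline{q(h_\sharp)}\cdot\nabla\psi_1$, by \eqref{iden}, and its coefficient lies in $\tau^a\Sy^0$. So it is linear in $\psi_1$ and bounded in $H^5_{b-1}$ by $C\tau^a\norm{\psi_1}_{6,b}$.

The difference of the first terms for $\Psi$ and $\Psi'$ is
\[
(\cA[h]-\cA[h'])\Delta(\Xi_\sharp+\psi_1)+(\cA[h']-A)\Delta(\psi_1-\psi_1').
\]
We have $\Delta\Xi_\sharp\in\Sy^{-1}$. For any $G$,
\[
|\Delta G|_{-1}\leqslant C\norm G_{6,b},\qquad\norm{\Delta G}_{5,b-1}\leqslant C\norm G_{7,b+1}.
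\]
By \eqref{tame} and \eqref{coef}, the $H^5_{b-1}$ norm of the difference is therefore at most
\[
C\big(\tau^ad(s)+|\psi-\psi'|_*\norm{\psi_1}_{7,b+1}+\eps\norm{\psi_1-\psi_1'}_{7,b+1}\big).
\]
The second term satisfies the same bound, by \eqref{avg}. Multiplying by $e^{\omega s}$ and taking the $L^2$ norm in $s$ gives the required estimate.

\smallskip\noindent\textbf{Estimate for $F_2$.}
Put $\zeta=\psi/H_\sharp$. Then $|\zeta|_0\leqslant\eps$ and $\norm\zeta_{6,b}\leqslant C\norm\psi_{6,b}$. Taylor's formula gives
\[
\tau^{1-a}\big(p(h)-p(h_\sharp)\big)+V\psi=\big(V+\tau p'(h_\sharp)\big)\psi+H_\sharp^{-k}\,\Gamma(h_\sharp,\zeta),
\]
where $\Gamma$ is smooth and vanishes to second order at $\zeta=0$.

For $|z|\leqslant R/2$, the coefficient $V+\tau p'(h_\sharp)$ is $V$ times a smooth function of $h^0$ that vanishes at $0$. For $|z|\geqslant R/2$, both of its terms satisfy the bounds of $\tau\Sy^0$. So it lies in $\tau^a\Sy^0$. By \eqref{moser}, the difference of these expressions for $\Psi$ and $\Psi'$ is bounded in $H^6_b$ by
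\[
C(\tau^a+\eps)\norm{\Psi-\Psi'}_{6,b}+C|\psi-\psi'|_*\big(\norm\Psi_{6,b}+\norm{\Psi'}_{6,b}\big).
\]

Finally, consider the two factors under $I$ in $\mathcal N$. The first is bounded in $H^5_{b-1}$ by $C(1+\norm{\psi_1}_{7,b+1})$. By \eqref{coef}, the second is bounded in $H^5_{b-1}$ by $C$, and its differences are bounded by $Cd(s)$. The space $H^5_{b-1}$ is an algebra, since $b<1$. So \eqref{hardy} gives
\[
\norm{\mathcal N(\Psi)-\mathcal N(\Psi')}_{6,b}\leqslant C\tau^a\Big(\norm{\psi_1-\psi_1'}_{7,b+1}+\big(1+\norm{\psi_1}_{7,b+1}\big)d(s)\Big).
\]
Taking weighted $L^2$ norms in $s$ completes the proof.\qed

\subsection{Proof of Theorem \ref{main}}
\ 

\smallskip\noindent\textbf{Step 1: construction.}
Fix $R$, then $\eps$ small, and then $T$ small. Map $\Psi$ to the solution of \eqref{lin} with source $F(\Psi)$ given by Lemma \ref{linear}. By Lemma \ref{nonlinear}, this is a contraction of the closed ball of radius $\eps$ in $\cX$. Through \eqref{ansatz}, its fixed point gives a solution of \eqref{Lag} on $[-T,0)$ with
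\begin{equation}\label{final}
h_\sharp/2\leqslant h\leqslant\min\{2h_\sharp,h_1\},\qquad\norm{\Psi(s)}_{6,b}\leqslant\eps\tau^\omega .
\end{equation}
Lemma \ref{lagr} then gives a solution $(\rho,u)$ of \eqref{NS}.

Since $\Psi(s_0)\in Z$, the functions $\xi(-T)$ and $h(-T)-\widetilde h$ are smooth. For small $T$ they are supported in $|z|\leqslant R$. So $\rho_0-\widetilde\rho$ and $u_0$ belong to $C_c^\infty(\R^2)$.

\smallskip\noindent\textbf{Step 2: identification with the smooth solution.}
Since $b<1$, we have $H^4_{b-2}\subset H^4(\R^2)$. So $\nabla^2\xi$ and $\overline{\Delta\xi}$ belong to $C([-T,0),H^4)$. The coefficients $\cA[h]$ and $\cB[h]$ have bounded derivatives up to order four, locally in time. The first equation of \eqref{Lag} therefore gives $h-\widetilde h\in C^1([-T,0),H^4)$.

The gradient of the second equation then shows that $\dpt\nabla\xi$ is continuous in $L^2$. So $\nabla\xi\in C([-T,0),H^5)$. Composing with the diffeomorphism $X^{-1}$, we obtain $(\rho-\widetilde\rho,u)\in C([-T,0),H^3)$. By uniqueness, $(\rho,u)$ is the smooth solution issued from its data.

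\smallskip\noindent\textbf{Step 3: the singularity.}
By \eqref{final}, $q$ is bounded. So $\rho$ is bounded below, $|X|\asymp|z|$ and $1-\rho\asymp h$. With \eqref{symb} this gives assertion (1). In particular the solution cannot be continued to $t=0$.

Locally uniformly in $y$, as $\tau\to0$, \eqref{final} gives
\[
\tau^{-a}h\to Q,\qquad\tau^{1/2-a}\nabla_z\xi\to\nabla\Xi,\qquad\overline q\to0 .
\]
Thus $X(t,\sqrt\tau y)/\sqrt\tau\to y$. Since $1-\rho=h(1+O(h))$, assertion (2) holds with $\mathcal Q=Q$ and $\mathcal U=\nabla\Xi$.

\smallskip\noindent\textbf{Step 4: the energy.}
We have $\rho\,dx=dz$. At $t=-T$ the integrand of $E_0$ vanishes for $|z|\geqslant R$. For $|z|\leqslant R$, with constants independent of $R$,
\[
|\nabla\xi_\sharp|^2\leqslant C|z|^{4a-2},\qquad\int_{\widetilde\rho}^{\rho}\frac{P(s)-P(\widetilde\rho)}{s^2}\,ds\leqslant Ch^{1-k}\leqslant C|z|^{4a-2}.
\]
The perturbation $T^a\psi_1(s_0)$ contributes at most $C_RT^{2a}$ to the kinetic energy. Hence
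\[
E_0\leqslant CR^{4a}+C_RT^{2a}.
\]
Choosing $R$ small and then $T$ small makes $E_0$ and $T$ as small as we wish. Undoing the normalization of Section \ref{sketch} completes the proof.\qed

\appendix
\section{Auxiliary computations}

\subsection{Proof of Lemma \ref{lagr}}
Write $z$ also for $|z|$, and put $r=|X|$ and $e=\xi_z/z$. We have
\begin{equation}\label{iden}
\overline{\Delta\xi}=2e,\qquad z\,\overline q_z=2(q-\overline q),\qquad\nabla\overline q\cdot\nabla\xi=(q-\overline q)\,\overline{\Delta\xi}.
\end{equation}
From $r^2=z^2(1+\overline q)$ we get $rr_z=z(1+q)$. So $X$ is a diffeomorphism with Jacobian $1+q$.

By \eqref{iden}, the first equation of \eqref{Lag} reads $\dpt q=\dvg((1+\overline q)\nabla\xi)$. Averaging gives $\dpt\overline q=2e(1+\overline q)$, that is, $\dpt X=eX=u(t,X)$. Thus $X$ is the flow of $u$, the mass equation holds, and $\nu\dvg u=\dpt h$ along the flow.

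Let $U=er$ be the radial velocity, and let $\mathcal F=\nu\dvg u-P=\dpt h-p(h)$. Since $u$ is a gradient, the momentum equation is
\[
\rho(\dpt u+u\cdot\nabla u)=\nabla\mathcal F-2e\nabla\mu .
\]
As $\partial_r=(\rho r/z)\partial_z$, this means $\dpt U=(r/z)(\mathcal F_z-2e\mu_z)$ at fixed $z$. Since $\xi_z=zU/r$, it is equivalent to
\[
\dpt\xi_z=\mathcal F_z-e(\xi+2\mu)_z .
\]
This is the $z$-derivative of the second equation of \eqref{Lag}.\qed

\subsection{Weighted spaces}\label{spaces}
The norm of $H^m_\beta$ has a dyadic description:
\[
\norm F_{m,\beta}^2\asymp\norm F_{H^m(|y|<2)}^2+\sum_{n\geqslant1}2^{-2n\beta}\norm{F(2^n\cdot)}_{H^m(1/2<|y|<2)}^2 .
\]
The usual Sobolev, interpolation, product and Moser inequalities can therefore be applied on each annulus and summed. This gives the following facts.

We have $|F|_\beta\leqslant C\norm F_{2,\beta}$. The gradient maps $H^{m+1}_\beta$ to $H^m_{\beta-1}$, and the embedding $H^{m+1}_\beta\subset H^m_{\beta+1}$ is compact. Multiplication by $\Sy^{\beta'}$ maps $H^m_\beta$ to $H^m_{\beta+\beta'}$, and $\Sy^{\beta'}\subset H^m_\beta$ if $\beta'<\beta$. For all $\beta_1,\beta_2$,
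\begin{equation}\label{tame}
\norm{FG}_{m,\beta}\leqslant C\big(|F|_{\beta_1}\norm G_{m,\beta-\beta_1}+\norm F_{m,\beta_2}|G|_{\beta-\beta_2}\big).
\end{equation}

Let $\Gamma$ be a smooth function of two variables, let $G\in\Sy^0$, and let $F,F'$ be bounded. Assume that the segment between $(G,F)$, $(G,F')$ and $(G,0)$ stays in a fixed compact subset of the domain of $\Gamma$. Then, for $m\geqslant2$,
\begin{equation}\label{moser}
\norm{\Gamma(G,F)-\Gamma(G,F')}_{m,\beta}\leqslant C\varkappa\norm{F-F'}_{m,\beta}+C|F-F'|_0\big(\norm F_{m,\beta}+\norm{F'}_{m,\beta}\big).
\end{equation}
Here $\varkappa=1$ in general, and $\varkappa=|F|_0+|F'|_0$ if $\partial_2\Gamma(\cdot,0)=0$.

For $0<s\leqslant1$, a change of variables gives $\norm{F(s\,\cdot)}_{m,\beta}\leqslant\max\{s^{-1},s^\beta\}\norm F_{m,\beta}$. By Minkowski's inequality, and by a direct computation for $\Sy^\beta$,
\begin{equation}\label{avg}
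F\mapsto\overline F\ \text{ is bounded on }L^\infty,\text{ and on }H^m_\beta\text{ and }\Sy^\beta\text{ for }\beta>-2 .
\end{equation}

Finally, for a radial vector field $W$, $m\geqslant2$ and $\beta>0$,
\begin{equation}\label{hardy}
\norm{IW}_{m+1,\beta}\leqslant C\norm W_{m,\beta-1}.
\end{equation}
Since $\nabla IW=W$, only the term of order zero needs an argument. On $|y|\leqslant1$ it is controlled by $\sup_{|y|\leqslant1}|W|$, and on $|y|\geqslant1$ by Hardy's inequality.

\begin{thebibliography}{99}
\small
\bibitem{BPZ} D. Bresch, C. Perrin, E. Zatorska, Singular limit of a Navier--Stokes system leading to a free/congested zones two-phase model, \emph{C. R. Math. Acad. Sci. Paris} 352 (2014).
\bibitem{BCG} T. Buckmaster, G. Cao-Labora, J. G\'omez-Serrano, Smooth imploding solutions for 3D compressible fluids, \emph{Forum Math. Pi} 13 (2025).
\bibitem{CS} N. F. Carnahan, K. E. Starling, Equation of state for nonattracting rigid spheres, \emph{J. Chem. Phys.} 51 (1969).
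\bibitem{CLZ} G.-Q. G. Chen, L. Liu, S. Zhu, Development of implosions of solutions to the three-dimensional degenerate compressible Navier--Stokes equations, arXiv:2603.10141.
\bibitem{DM} R. Danchin, P. B. Mucha, Compressible Navier--Stokes equations with ripped density, \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem{EN} K.-J. Engel, R. Nagel, \emph{One-Parameter Semigroups for Linear Evolution Equations}, Springer, 2000.
\bibitem{FLM} E. Feireisl, Y. Lu, J. M\'alek, On PDE analysis of flows of quasi-incompressible fluids, \emph{Z. Angew. Math. Mech.} 96 (2016).
\bibitem{FLN} E. Feireisl, Y. Lu, A. Novotn\'y, Weak-strong uniqueness for the compressible Navier--Stokes equations with a hard-sphere pressure law, \emph{Sci. China Math.} 61 (2018).
\bibitem{FZ} E. Feireisl, P. Zhang, Quasi-neutral limit for a model of viscous plasma, \emph{Arch. Ration. Mech. Anal.} 197 (2010).
\bibitem{H95} D. Hoff, Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data, \emph{J. Differential Equations} 120 (1995).
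\bibitem{H02} D. Hoff, Dynamics of singularity surfaces for compressible, viscous flows in two space dimensions, \emph{Comm. Pure Appl. Math.} 55 (2002).
\bibitem{HL} X. Huang, J. Li, Global classical solution to the Cauchy problem of 2D barotropic compressible Navier--Stokes system with vacuum and large initial data, arXiv:1207.3746.
\bibitem{KS} A. V. Kazhikhov, V. V. Shelukhin, Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas, \emph{J. Appl. Math. Mech.} 41 (1977).
\bibitem{LX} J. Li, Z. Xin, Global well-posedness and large time asymptotic behavior of classical solutions to the compressible Navier--Stokes equations with vacuum, arXiv:1310.1673.
\bibitem{LZ} X. Liao, S. M. Zodji, Global-in-time well-posedness of the compressible Navier--Stokes equations with striated density, arXiv:2405.11900.
\bibitem{MN} A. Matsumura, T. Nishida, The initial value problem for the equations of motion of viscous and heat-conductive gases, \emph{J. Math. Kyoto Univ.} 20 (1980).
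\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid I, II, \emph{Ann. of Math.} 196 (2022).
\bibitem{PZ} C. Perrin, E. Zatorska, Free/congested two-phase model from weak solutions to multi-dimensional compressible Navier--Stokes equations, \emph{Comm. Partial Differential Equations} 40 (2015).
\bibitem{Se} D. Serre, Local existence for viscous system of conservation laws: $H^s$-data with $s>1+d/2$, \emph{Contemp. Math.} 526 (2010).
\bibitem{SZ} Y. Sun, Z. Zhang, A blow-up criterion of strong solutions to the 2D compressible Navier--Stokes equations, \emph{Sci. China Math.} 54 (2011).
\bibitem{SW} P. Szmolyan, M. Wechselberger, Canards in $\R^3$, \emph{J. Differential Equations} 177 (2001).
\bibitem{VK} V. A. Vaigant, A. V. Kazhikhov, On existence of global solutions to the two-dimensional Navier--Stokes equations for a compressible viscous fluid, \emph{Siberian Math. J.} 36 (1995).
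\bibitem{VH} A. I. Vol'pert, S. I. Hudjaev, On the Cauchy problem for composite systems of nonlinear differential equations, \emph{Math. USSR Sb.} 16 (1972).
\bibitem{X} Z. Xin, Blowup of smooth solutions to the compressible Navier--Stokes equation with compact density, \emph{Comm. Pure Appl. Math.} 51 (1998).
\bibitem{Z} S. M. Zodji, Discontinuous solutions for the Navier--Stokes equations with density-dependent viscosity, arXiv preprint, 2023.
\end{thebibliography}

\end{document}
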